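# The Siegel–Shidlovskii theorem in several variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the transcendence degree of the values of E-functions of several variables at algebraic points. For the solutions of a linear system of partial differential equations, and outside a hypersurface, it falls below the transcendence degree of the functions only because of Lindemann–Weierstrass relations among exponentials.

## 1 Introduction

Let $f_1,\ldots,f_m$ be E-functions of one variable forming a solution of a linear differential system over $\overline{\mathbb Q}(z)$, and let $\alpha\neq0$ be an algebraic number that is not a pole of the system. The Siegel–Shidlovskii theorem [Shi89] states that the numbers $f_i(\alpha)$ have the same transcendence degree over $\overline{\mathbb Q}$ as the functions $f_i$ have over $\overline{\mathbb Q}(z)$. The literal analogue in several variables is false. The functions $e^{x_1},e^{x_2}$ are algebraically independent, but their values are dependent on a Zariski dense set of algebraic points. In this article we find and prove the correct statement.

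Write $k=\overline{\mathbb Q}\subseteq\mathbb C$ and $x=(x_1,\ldots,x_d)$. A series $f=\sum_\mu a_\mu x^\mu/|\mu|!\in k[[x]]$ is an *E-function* if its partial derivatives span a finite dimensional $k(x)$-vector space and there is a constant $C$ with the following property. For every $j$, the $a_\mu$ with $|\mu|\le j$ have all conjugates bounded by $C^{j+1}$ and have a common denominator bounded by $C^{j+1}$. Such a function is entire. For $d=1$ this is the usual (strict) definition. Examples are one-variable E-functions evaluated at linear forms, and $\int_0^1\exp(x_1t+\ldots+x_dt^d)\,dt$.

**Theorem 1.1** (Theorem 2.17). *Let $f=(f_1,\ldots,f_m)$ be E-functions of $d$ variables and let $Y\subseteq\mathbb A^d_k$ be an irreducible closed subvariety. There exist a smooth irreducible affine variety $S$, an étale morphism $u\colon S\to Y$ and a finitely generated additive subgroup $\Lambda\subseteq k[S]$ such that, for every $s\in S(k)$,*
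$$\operatorname{trdeg}_k k\big(f(u(s))\big)=\min_{\Gamma\le\Lambda}\big(\tau(\Gamma)+\operatorname{rank}\Gamma(s)\big).\tag{1}$$
*Moreover, the minimum can be restricted to a finite set of subgroups that does not depend on $s$.*

Here $\Gamma(s)=\{\lambda(s)\mid\lambda\in\Gamma\}$, and $\tau(\Gamma)$ is the transcendence degree of the functions $f_i\circ u$ over $k(S)(e^\lambda\mid\lambda\in\Gamma)$, computed in the field of meromorphic functions on $S(\mathbb C)$. The elements of $\Lambda$ are algebraic functions on $Y$, and a point of $S$ is a point of a dense open subset of $Y$ with a choice of branches. By noetherian induction, finitely many formulas of the form (1) cover all of $k^d$.

The minimum cannot be avoided in general. For $f=(e^{x_1},e^{x_2},e^{x_3}+e^{x_4})$, the transcendence degree at $\alpha$ is the smaller of $1+\operatorname{rank}\langle\alpha_1,\alpha_2\rangle$ and $\operatorname{rank}\langle\alpha_1,\ldots,\alpha_4\rangle$. For the solution of a system, however, a single group suffices.

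**Corollary 1.2** (Corollary 2.18). *Assume that the field $k(x)(f)$ is stable under all $\partial/\partial x_i$, and let $\tau$ be its transcendence degree over $k(x)$. Take $Y=\mathbb A^d$, and let $\Lambda_f$ consist of those $\lambda\in\Lambda$ for which $e^\lambda$ is algebraic over $k(x)(f)$. Then*
$$\operatorname{trdeg}_k k\big(f(u(s))\big)=\tau-\operatorname{rank}\{\lambda\in\Lambda_f\mid\lambda(s)=0\}\qquad\text{for all } s\in S(k).$$
*In particular, if no exponential of a nonconstant algebraic function is algebraic over $k(x)(f)$, then the values have transcendence degree $\tau$ at all algebraic points outside a hypersurface.*

For $f_i=e^{x_i}$ this is the formula of the Lindemann–Weierstrass theorem. We also show that, outside a hypersurface, all relations among the values lift to relations among the functions whenever the transcendence degree does not drop (Corollary 2.19). Finally, the algebraic points at which an E-function takes an algebraic value form a Zariski closed set (Corollary 2.20).

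In one variable the theory is very complete. Relations lift [NS96, Beu06], they can be computed [AR18, FR19], and there are quantitative versions [AF26]. In several variables, the theorems of Bombieri [Bom70] and Gasbarri [Gas10] concern points where the values lie in a fixed number field and do not give algebraic independence. Delaygue [Del22] proves linear independence for values of one-variable E-functions at several points. To our knowledge, no general algebraic independence theorem like Theorem 1.1 was available.

At a single point $\alpha$ one can apply the Siegel–Shidlovskii theorem to $z\mapsto f(z\alpha)$. The problem is to control the functional relations on this line as $\alpha$ varies, which is a question about specializing differential Galois groups. The general specialization theorems of Hrushovski [Hru02, Section V] and Feng and Wibmer [FW22] discard a countable union of proper subvarieties, which may be Zariski dense, and do not determine the group there. We show that in a family of E-functions the subgroup generated by the unipotent elements is preserved on a Zariski *open* set.

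Treating this subgroup separately from the torus quotient is Hrushovski's idea. The use of fixed local exponents to obtain constructibility goes back to Singer [Sin93]. To pass from systems to arbitrary tuples we use the "weak CIT" theorem [Zil02, BMZ07, Kir09], a consequence of Ax's theorem [Ax71].

## 2 Values of E-functions of several variables

Throughout, $k=\overline{\mathbb Q}$, $K$ is an algebraically closed field of characteristic zero and $\partial=d/dz$. For a linear algebraic group $G$ we write $G^0$ for the identity component and $G^u$ for the subgroup generated by the unipotent elements. The group $G^u$ is closed, connected and normal, it has no nontrivial characters, and $G^0/G^u$ is a torus. Representations are rational and finite dimensional. Those of $\mathrm{GL}_n$ are taken to be defined over $\mathbb Q$.

We first study the Galois groups of the equations satisfied by E-functions, and then their behaviour in families. A statement on intersections with subtori completes the preparation for the proof of the main theorem.

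### 2.1 Differential Galois theory

We refer to [vdPS03] for the facts recalled here. Let $A\in K[z^{\pm1}]^{n\times n}$, and let $\Phi\in \mathrm{GL}_n(K[[z-1]])$ be the fundamental matrix of $\partial y=Ay$ with $\Phi(1)=I$. Then $L=K(z)(\Phi)$ is a Picard–Vessiot field. We identify its differential Galois group $G$ with a closed subgroup of $\mathrm{GL}_n(K)$ by $g(\Phi)=\Phi g$. Put
$$R=K[z^{\pm1}][\Phi,\det\Phi^{-1}].$$
For a representation $\rho\colon\mathrm{GL}_n\to\mathrm{GL}(W)$, the matrix $\rho(\Phi)$ has entries in $R$ and is a fundamental matrix for $A_\rho=d\rho(A)$.

Let $\mathcal O=K[z]_{(z-1)}$. A *frame* for a subspace $\mathfrak h\subseteq K^{n\times n}$ is a tuple $X_1,\ldots,X_h\in K[z]^{n\times n}$ such that the $X_i(1)$ are a basis of $\mathfrak h$ and
$$\partial X_i-[A,X_i]=\sum_jc_{ij}X_j\qquad\text{with } c_{ij}\in\mathcal O.$$

**Lemma 2.1.** *Assume that $A=\operatorname{diag}(A_0,\lambda_1,\ldots,\lambda_r)$ is block diagonal with $\lambda_i\in K$. Let $y=(y_0,e^{\lambda_1z},\ldots,e^{\lambda_rz})\in K[[z]]^n$ be a solution, and let $H\le G$ be the kernel of the action on the last $r$ coordinates. Then $\mathfrak h=\operatorname{Lie}H$ has a frame. For every frame, the transcendence degree of $K(z)(y)$ over $K(z)(e^{\lambda_1z},\ldots,e^{\lambda_rz})$ is the rank of the matrix $(X_1y,\ldots,X_hy)$.*

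*Proof.* Since $H$ is normal, the subspace $\Phi(\mathfrak h\otimes L)\Phi^{-1}$ of $L^{n\times n}$ is $G$-stable, so it is defined over $K(z)$. It is also stable under $X\mapsto\partial X-[A,X]$. An $\mathcal O$-basis of its intersection with $\mathcal O^{n\times n}$ is a frame, once denominators are cleared.

The differential field $K(z)(y)$ has constants $K$, so it embeds into $L$. The embedding sends $y$ to $\Phi v$ for some $v\in K^n$ whose last $r$ coordinates are nonzero. By the Galois correspondence, the transcendence degree in question is $\dim H-\dim H_v=\dim\mathfrak hv$.

For any frame, the matrices $Z_i=\Phi^{-1}X_i\Phi$ satisfy $\partial Z_i=\sum_jc_{ij}Z_j$. They are therefore obtained from the $X_i(1)$ by a matrix in $\mathrm{GL}_h(K[[z-1]])$. Hence the vectors $X_i\Phi v=\Phi Z_iv$ have rank $\dim\mathfrak hv$. ∎

### 2.2 Differential equations of type E

In this section we isolate the local properties of the equations satisfied by E-functions and derive their Galois theoretic consequences. For $a\in K^\times$ put $U_a=K[[z-a]]$, and put
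$$U_0=\bigcup_{q\ge1}K((z^{1/q}))[\log z],\qquad U_\infty=\bigoplus_{\lambda\in K}\ \bigcup_{q\geq 1}K((z^{-1/q}))[\log z]\,e^{\lambda z}.$$
These are differential domains whose fraction fields have constants $K$. We will use the following fact.

$(*)$ *A nonzero solution in $U_0$ or $U_\infty$ of $\partial w=hw$, with $h$ a Puiseux series, has the form $ge^{\lambda z}$ with $g$ a Puiseux series. In $U_0$ we have $\lambda=0$.*

Indeed, take a nonzero $e^{\lambda z}$-component of $w$. Its leading coefficient with respect to $\log z$ is again a solution, and hence a constant multiple of $w$.

**Definition 2.2.** An operator $P\in K[z][\partial]$ of order $n$, or a system $\partial y=Ay$ with $A\in K[z^{\pm1}]^{n\times n}$, is *of type E* if it has $n$ linearly independent solutions over $U_a$ for every $a\in\mathbb P^1(K)$.

For systems the condition is automatic at $a\in K^\times$, and at $0$ and $\infty$ it is invariant under gauge transformations over $K(z)$. By $(*)$, the fundamental matrices at $0$ and $\infty$ are invertible over $U_0$ and $U_\infty$. So if $A$ is of type E, then so is every $A_\rho$.

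**Theorem 2.3** (André [And00, Theorems 4.2 and 4.3]). *An operator of minimal order in $k[z][\partial]$ annihilating a nonzero E-function of one variable is of type E.*

André proves these local properties for E-operators, and they pass to right factors.

We recall how type E is read off from an operator $P$ of order $n$. Write $z^nP=\sum_j z^jQ_j(z\partial)$. Let $\operatorname{ind}_0(P)$ and $\operatorname{ind}_\infty(P)$ be the nonzero $Q_j$ with the smallest and the largest index. Define $\operatorname{ind}_a(P)$ by translation. Write also $P=\sum_jz^jP_j(\partial)$, and let $\chi_P$ be the nonzero $P_j$ with the largest index. Finally, put $P^{(\lambda)}=e^{-\lambda z}Pe^{\lambda z}$. If $\chi_P(\lambda)\ne0$, then $\operatorname{ind}_\infty(P^{(\lambda)})$ is constant.

The *exponents* of $P$ are the roots of the polynomials $\operatorname{ind}_\infty(P^{(\lambda)})$, together with the roots of $\operatorname{ind}_a(P)$ for $a=0$ and for the finite singular points $a$. By the formal local theory [vdPS03, Chapter 3], $P$ is of type E if and only if the following conditions hold.

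- All exponents are rational.
- We have $\deg\operatorname{ind}_0(P)=n=\sum_\lambda\deg\operatorname{ind}_\infty(P^{(\lambda)})$.
- At each singular point $a\in K^\times$, the polynomial $\operatorname{ind}_a(P)$ has $n$ distinct roots in $\mathbb Z_{\ge0}$. Moreover, if $e$ is the largest root, the linear recurrence for the first $e+1$ Taylor coefficients of a solution at $a$ has an $n$-dimensional solution space.

**Lemma 2.4.** *Let $F\in K[[z]]$ be nonzero with a minimal operator $P$ of type E and order $n$. There are $y_1,\ldots,y_n\in K[z][\partial]F$ that form a solution of a system of type E, gauge equivalent to the companion system of $P$, such that $F\in\sum_iK[z^{\pm1}]y_i$.*

*Proof.* Write $\partial^lF=\sum_{i<n}r_{li}\partial^iF$ with $r_{li}\in K(z)$. The same identities hold for all solutions of $P$. The finite poles of the $r_{li}$ are singular points of $P$. At $a\in K^\times$, Cramer's rule bounds the pole orders, independently of $l$, by the order of the Wronskian of a basis of solutions in $K[[z-a]]$.

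Thus the $K[z^{\pm1}]$-module generated by all $\partial^lF$ is free of rank $n$. It is stable under $\partial$. Take a basis and multiply it by a large power of $z$. ∎

Put $\varepsilon_\lambda=e^{\lambda(z-1)}$. Let $\mathcal E\subseteq K[[z-1]]$ be the span of the linearly independent series $z^a\varepsilon_\lambda$ with $a\in\mathbb Q$ and $\lambda\in K$. The $\lambda$'s occurring in an element of $\mathcal E$ are its *frequencies*. An element is *pure* if it has exactly one frequency.

**Lemma 2.5.** *Suppose that $P\ne0$ annihilates the pure element $\varepsilon_\lambda\sum_a b_az^a$. Then $\chi_P(\lambda)=0$, and the smallest and the largest $a$ with $b_a\neq0$ are exponents of $P$.*

*Proof.* Compare lowest terms in $P(e^{\lambda z}\sum b_az^a)=0$ and highest terms in $P^{(\lambda)}(\sum b_az^a)=0$. The smallest $a$ is a root of $\operatorname{ind}_0(P)$ and the largest is a root of $\operatorname{ind}_\infty(P^{(\lambda)})$. In particular, the latter polynomial is not constant. ∎

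**Lemma 2.6.** *If $A$ is of type E, then every eigenvector $w\in R$ of $G^0$ is a pure element of $\mathcal E$.*

*Proof.* Let $L_0=L^{G^0}$, a finite Galois extension of $K(z)$. It contains $h=\partial w/w$. For every $a\in\mathbb P^1(K)$ there is a differential embedding of $L$ into the fraction field of $U_a$ that maps $R$ into $U_a$. It sends $L_0$ to Puiseux series and so defines a place of $L_0$ above $a$. Composing with elements of $G$ gives all places above $a$.

It follows that $L_0$ is unramified over $K^\times$, so $L_0=K(t)$ with $t=z^{1/q}$. It also follows that, at the places above $K^\times$, the form $h\,dz$ has at most simple poles, with residues in $\mathbb Z_{\geq0}$. By $(*)$, it has at most a simple pole with rational residue at $t=0$, and for some $\lambda$ the form $(h-\lambda)dz$ has at most a simple pole at $t=\infty$. Hence
$$(h-\lambda)dz=d\log\big(t^bp(t)\big)\qquad\text{with } b\in\mathbb Q,\ p\in K[t].$$
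So $w$ is a constant multiple of $t^bp(t)\varepsilon_\lambda$. ∎

**Lemma 2.7.** *Let $A$ be of type E.*

1. *For a representation $\rho\colon\mathrm{GL}_n\to\mathrm{GL}(W)$, the map $w\mapsto\rho(\Phi)w$ identifies $W^{G^u}$ with the space of solutions of $\partial y=A_\rho y$ with entries in $\mathcal E$.*
2. *There are $\mathbb Z$-linearly independent $\lambda_1,\ldots,\lambda_r\in K$ with the following property. If $\widetilde G$ is the Galois group of $\operatorname{diag}(A,\lambda_1,\ldots,\lambda_r)$ and $H$ is the kernel of its action on the last $r$ coordinates, then $H^0=\widetilde G^u$.*

*Proof.* (1) Since $G^0/G^u$ is a torus, $W^{G^u}$ is spanned by eigenvectors of $G^0$. By Lemma 2.6 these give solutions with entries in $\mathcal E$.

Conversely, finitely many elements of $\mathcal E\cap L$ lie in a Picard–Vessiot field $M\subseteq K((z-1))$ with diagonalizable Galois group. Then $L\cap M$ is also a Picard–Vessiot field with diagonalizable group. This group is a quotient of $G$, so $G^u$ fixes $L\cap M$.

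(2) As $G^u$ has no nontrivial characters, Chevalley's theorem shows that it is the stabilizer in $\mathrm{GL}_n$ of a vector $w$ in some representation $\rho$. So $L^{G^u}$ is generated by the entries of $\rho(\Phi)w$, which lie in $\mathcal E$. Let $\lambda_1,\ldots,\lambda_r$ be a basis of the group generated by their frequencies.

Then $L^{G^u}$ is algebraic over $K(z)(\varepsilon_{\lambda_1},\ldots,\varepsilon_{\lambda_r})$, so it is fixed by $H^0$. Thus the projection $\widetilde G\to G$ embeds $H^0$ into $G^u$. On the other hand, $\widetilde G^u\subseteq H^0$, and $\widetilde G^u$ maps onto $G^u$. Hence $H^0=\widetilde G^u$. ∎

### 2.3 Groups generated by unipotent elements

The next lemma allows us to recognize $G^u$ from its invariants in a single representation.

**Lemma 2.8.** *Let $N\le\mathrm{GL}_n(K)$ be a closed subgroup with $N=N^u$. There is a representation $W$ of $\mathrm{GL}_n$ such that $\dim W^U>\dim W^N$ for every proper closed subgroup $U<N$ with $U=U^u$.*

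*Proof.* Let $\mathfrak n=\operatorname{Lie}N$ and consider the $N$-module
$$W_0=\textstyle\bigwedge^\bullet\mathfrak n\ \oplus\ \mathfrak n^*\ \oplus\ \big(K\oplus\operatorname{Hom}(N,\mathbb G_a)\big),$$
where the action on the last summand is $g(a,\psi)=(a+\psi(g),\psi)$. Since $N$ has no nontrivial characters, it is observable in $\mathrm{GL}_n$. That is, every $N$-module embeds into a $\mathrm{GL}_n$-module [BHM63]. Let $W$ be a $\mathrm{GL}_n$-module containing $W_0$.

Suppose that $U=U^u\le N$ and $W^U=W^N$. Then $W_0^U=W_0^N$. Put $\mathfrak u=\operatorname{Lie}U$. The group $U$ fixes the line $\bigwedge^{\dim U}\mathfrak u$ pointwise, so $N$ does too. Thus $U$ is normal in $N$.

Consequently $U$ acts trivially on $(\mathfrak n/\mathfrak u)^*\subseteq\mathfrak n^*$, and so does $N$. Hence $N/U$ is commutative. Being generated by unipotent elements, it is a vector group. If it were nontrivial, there would be a nonzero $\psi\in\operatorname{Hom}(N,\mathbb G_a)$ vanishing on $U$. Then $(0,\psi)$ would be fixed by $U$ but not by $N$. So $U=N$. ∎

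### 2.4 Specializations

In this section $B$ is a finitely generated $k$-algebra and an integral domain, and $K$ is the algebraic closure of its fraction field. A *specialization* is a morphism $c\colon B\to k$ of $k$-algebras. A superscript $c$ means that $c$ is applied to all coefficients.

To *enlarge* $B$ means to replace it by a larger finitely generated subalgebra of $K$. By enlarging $B$ we can make finitely many given nonzero elements of $K$ units of $B$. In particular, we can arrange that a given matrix keeps its rank under all specializations.

**Lemma 2.9.** *Let $\mathcal P$ be a finite set of nonzero operators in $K[z][\partial]$. After enlarging $B$, the following holds.*

1. *For $P\in\mathcal P$, the exponents of $P$ and the roots of $\chi_P$ lie in $B$. For every $c$, their images are the exponents of $P^c$ and the roots of $\chi_{P^c}$.*
2. *Call $c$ **admissible** if it maps no exponent outside $\mathbb Q$ of a member of $\mathcal P$ into $\mathbb Q$. For admissible $c$, an operator $P\in\mathcal P$ is of type E if and only if $P^c$ is.*
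3. *Admissible specializations exist, also after any further enlargement of $B$.*

*Proof.* Adjoin to $B$ the coefficients, the singular points and the exponents of each $P$, and the roots of $\chi_P$. Invert the nonzero coefficients of $P$, the nonzero singular points, the differences of distinct roots of $\chi_P$, and the leading coefficients of the indicial polynomials that define the exponents. Then $\chi_P$ and these indicial polynomials commute with specialization and keep their degrees. This proves (1).

We may also assume that the finite linear systems in the criterion of Section 2.2 keep their ranks. If all exponents of $P$ are rational, the criterion then reads the same for $P$ and $P^c$. Otherwise it fails for $P$, and it fails for $P^c$ whenever $c$ is admissible. This proves (2).

For (3) we may assume that $S=\operatorname{Spec}B$ is smooth. Exponents in $k$ are fixed by every $c$. A nonconstant exponent is an open map $S(\mathbb C)\to\mathbb C$, so it takes real values only on a closed nowhere dense set. Since $S(k)$ is dense in $S(\mathbb C)$ for the euclidean topology, some point of $S(k)$ avoids these finitely many sets. ∎

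If all members of $\mathcal P$ are of type E, then every $c$ is admissible. Using a cyclic vector with polynomial entries, we see that a system of type E also remains of type E under all specializations, after enlarging $B$.

**Definition 2.10.** A *family of E-functions* is a series $F\in B[[z]]$ that is annihilated by a nonzero operator in $K[z][\partial]$ and such that $F^c$ is an E-function for every $c$.

This property is preserved under enlarging $B$ and under applying operators from $B[z][\partial]$. We now extend André's theorem to families. The difficulty is that a minimal operator need not stay minimal under specialization.

**Proposition 2.11.** *A minimal operator $P\in K[z][\partial]$ of a nonzero family of E-functions $F$ is of type E.*

*Proof.* Let $n$ be the order of $P$, and let $1\le j<n$. Given solutions $\varphi_1,\ldots,\varphi_j$ of $P$, form the $(j+1)\times j$ matrix of their derivatives of orders $0,\ldots,j$. Let $w_i$ be the minor that omits the derivatives of order $i$.

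The $w_i$ are coordinates of a solution of the $j$-th exterior power of the companion system of $P$. The successive derivatives of a coordinate are linear forms in the solution. A linear dependence over $K[z]$ among these forms gives a nonzero operator $P_{ji}$ annihilating $w_i$. After enlarging $B$, these dependences specialize. So $P_{ji}^c$ annihilates the corresponding minors for $P^c$.

Apply Lemma 2.9 to $P$ and all $P_{ji}$. Let $\Delta\geq0$ be an integer bounding all differences between rational exponents of the operators $P_{ji}$. The series $z^a\partial^iF$ with $0\le a\le\Delta$ and $0\le i<n$ are linearly independent over $K$. After inverting a minor, they stay independent under every specialization. Now fix an admissible $c$.

We claim that $P^c$ is a minimal operator of $F^c$. Suppose instead that a minimal operator $M$ of $F^c$ has order $j<n$. Then $j\geq1$ and $M$ is a right factor of $P^c$. By Theorem 2.3 and Lemma 2.4, $M$ has a basis of solutions in the ring $R$ of a system of type E over $k$. Form the minors $w_0,\ldots,w_j\in R$ of this basis. The operator $\sum_i(-1)^iw_i\partial^i$ is proportional to $M$, so the ratios of the nonzero $w_i$ lie in $k(z)$.

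The nonzero $w_i$ are eigenvectors of the whole Galois group. Hence they are pure by Lemma 2.6, and they satisfy first order equations over $k(z)$. Splitting $w_i$ according to the classes modulo $\mathbb Z$ of the powers of $z$ gives solutions of the same first order equation, so only one class occurs. Since the ratios are rational functions, this class and the frequency $\lambda$ do not depend on $i$.

By Lemma 2.5, the extreme powers of $z$ in $w_i$ are exponents of $P^c_{ji}$. They are rational, so by admissibility they are exponents of $P_{ji}$. Dividing all $w_i$ by a suitable $z^a\varepsilon_\lambda$ therefore gives polynomials of degree at most $\Delta$. This contradicts the independence of the $z^a\partial^iF^c$ and proves the claim.

Thus $P^c$ is of type E by Theorem 2.3, and $P$ is of type E by Lemma 2.9. ∎

**Lemma 2.12.** *Let $A\in K[z^{\pm1}]^{n\times n}$ be of type E. After enlarging $B$, for every $c$ the space of solutions of $\partial y=A^cy$ with entries in $\mathcal E$ has dimension at most that of the corresponding space for $A$.*

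*Proof.* Let $\ell_0$ be the $i$-th coordinate form and put $\ell_{j+1}=\partial\ell_j+\ell_jA$. The first linear dependence over $K[z]$ among the $\ell_j$ gives an operator $P_i$ whose solutions are exactly the $i$-th coordinates of the solutions of $\partial y=Ay$. So $P_i$ is of type E. After enlarging $B$, the operator $P_i^c$ annihilates the $i$-th coordinates of the solutions of $\partial y=A^cy$.

Apply Lemma 2.9 to the $P_i$. Let $J$ be the set of all roots of the $\chi_{P_i}$, and invert the differences of its distinct elements. Let $I$ be the finite set of rational numbers that are congruent modulo $\mathbb Z$ to an exponent of some $P_i$ and lie between the smallest and the largest of all these exponents.

Split a solution of $\partial y=A^cy$ with entries in $\mathcal E$ according to frequencies and to classes of powers of $z$ modulo $\mathbb Z$. Each part is a solution, because the entries of $A^c$ are Laurent polynomials. By Lemma 2.5 the solution therefore has the form
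$$\sum_{a\in I,\ \lambda\in J}v_{a,\lambda}\,z^a\varepsilon_{\lambda^c},\qquad v_{a,\lambda}\in k^n.$$
The equation $\partial y=A^cy$ is a finite linear system for the $v_{a,\lambda}$. It is the specialization of the analogous system for $A$, and we may assume that the rank is preserved. ∎

The following theorem is the key step. It holds for *all* specializations, including those for which the Galois group drops.

**Theorem 2.13.** *Let $y_0$ be a solution with entries in $B[[z]]$ of a system $\partial y=A_0y$ of type E. After enlarging $B$, there are $\mathbb Z$-linearly independent $\lambda_1,\ldots,\lambda_r\in B$ and an integer $\nu$ such that $y=(y_0,e^{\lambda_1z},\ldots,e^{\lambda_rz})$ satisfies*
$$\operatorname{trdeg}_{K(z)}K(z)(y)=\nu+r$$
*and, for every specialization $c$,*
$$\operatorname{trdeg}_{k(z)}k(z)(y^c)=\nu+\operatorname{rank}\langle\lambda_1^c,\ldots,\lambda_r^c\rangle.$$

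*Proof.* Choose the $\lambda_i$ by Lemma 2.7(2) and put $A=\operatorname{diag}(A_0,\lambda_1,\ldots,\lambda_r)$, a matrix of size $n$. We may assume that every $A^c$ is of type E. Let $G$ and $G_c$ be the Galois groups of $A$ and $A^c$. Let $H$ and $H_c$ be their subgroups from Lemma 2.1. Then $\mathfrak h=\operatorname{Lie}H=\operatorname{Lie}G^u$. Fix a basis of $\mathfrak h$ with entries in $B$ that stays independent under every $c$, and let $\mathfrak h^c$ be the span of its specialization. We will show that $\operatorname{Lie}H_c=\mathfrak h^c$.

*The upper bound.* By Chevalley's theorem, $G^0$ is the stabilizer of a line $Kw$ in a representation $\rho'$ of $\mathrm{GL}_n$. So $\mathfrak h$ consists of the matrices $X$ whose last $r$ rows vanish and that satisfy $d\rho'(X)w\in Kw$. After enlarging $B$, we have $w^c\neq0$, and $\mathfrak h^c$ has the same description in terms of $w^c$.

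By Lemma 2.6 the nonzero entries of $\rho'(\Phi)w$ are pure. Their ratios are fixed by $G^0$, so they are algebraic, and hence all entries have the same frequency. Assume that this frequency and all coefficients lie in $B$. Specializing, we obtain the solution of $\partial y=A^c_{\rho'}y$ with value $w^c$ at $z=1$. The ratios of its nonzero entries are algebraic over $k(z)$, so they are fixed by $G_c^0$. Thus $G_c^0$ stabilizes $kw^c$, and
$$\operatorname{Lie}G_c^u\subseteq\operatorname{Lie}H_c\subseteq\mathfrak h^c.\tag{2}$$

*The lower bound.* Let $\rho\colon\mathrm{GL}_n\to\mathrm{GL}(W)$ be given by Lemma 2.8 for $N=G^u$, and put $\omega=\dim W^{G^u}$. For nilpotent matrices $X_i$, the one-parameter groups $\exp(KX_i)$ generate a closed connected group whose Lie algebra is generated by the $X_i$. So Lemma 2.8 gives the following statement.

> If $X_1,\ldots,X_{n^2}\in\mathfrak h$ are nilpotent and the common kernel of the $d\rho(X_i)$ has dimension at most $\omega$, then the $X_i$ generate a Lie algebra containing $\mathfrak h$.

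This is a first order statement about the entries of the chosen basis of $\mathfrak h$. By quantifier elimination for algebraically closed fields, it holds for every $\mathfrak h^c$ over $k$ after enlarging $B$.

By Lemma 2.7(1), applied over $K$ and over $k$, and by Lemma 2.12 for $A_\rho$, we may assume that $\dim W^{G_c^u}\le\omega$ for all $c$. The Lie algebra of $G^u_c$ is generated by $n^2$ nilpotent elements, and these lie in $\mathfrak h^c$ by (2). Hence it contains $\mathfrak h^c$, and equality holds throughout (2).

*The transcendence degree.* Let $X_1,\ldots,X_h$ be a frame for $\mathfrak h$, and let $\nu$ be the rank of $(X_1y,\ldots,X_hy)$. After enlarging $B$, the $X_i^c$ form a frame for $\mathfrak h^c=\operatorname{Lie}H_c$ with respect to $A^c$. We may also invert a nonzero Taylor coefficient of a nonzero $\nu\times\nu$ minor. Then $(X_1^cy^c,\ldots,X_h^cy^c)$ has rank $\nu$ for every $c$.

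Both formulas now follow from Lemma 2.1, because the transcendence degree of a set of exponentials $e^{\lambda z}$ over the rational functions is the rank of the group generated by the $\lambda$'s. ∎

### 2.5 Intersections with subtori

Theorem 2.13 concerns all entries of a solution. To treat arbitrary functions of these entries we use the following result.

**Theorem 2.14** (Weak CIT, [Kir09, Theorem 4.6]). *Let $(V_q)$ be an algebraic family of closed subvarieties of a complex algebraic torus $T$. There is a finite set of proper subtori with the following property. If $T_0$ is a subtorus, $a\in T$, and $C$ is an irreducible component of $V_q\cap aT_0$ with*
$$\dim C>\dim V_q+\dim T_0-\dim T,$$
*then $C$ lies in a coset of one of these finitely many subtori.*

We need a standard refinement (cf. [Kir09]) and include its proof.

**Lemma 2.15.** *For $(V_q)$ as above there is a finite set $\mathcal H$ of subtori with the following property. Let $C\subseteq V_q$ be irreducible and contained in a coset of a subtorus $T_0$. Then there are $H\in\mathcal H$ and an irreducible variety $D$, contained in a coset of $H$, such that $C\subseteq D\subseteq V_q$ and*
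$$\dim C\le\dim D+\dim(T_0\cap H)-\dim H.$$

*Proof.* We use induction on $\dim T$. The irreducible components of the $V_q$ belong to finitely many algebraic families, and we apply Theorem 2.14 to these. Let $D$ be a component of $V_q$ containing $C$. If the inequality holds for $D$ and $H=T$, we are done.

Otherwise $C\subseteq aH_1$ for some $a\in T$ and one of finitely many proper subtori $H_1$. Apply the induction hypothesis in $H_1$ to the family $(a^{-1}V_q\cap H_1)_{a,q}$, the subvariety $a^{-1}C$ and the subtorus $(T_0\cap H_1)^0$. Then translate back by $a$. ∎

Now let $S$ and $X$ be irreducible varieties over $k$, and let $T=\mathbb G_m^r$. Let $(\sigma,\pi)\colon X\to S\times T$ be a dominant morphism with general fibre of dimension $\nu$, and let $\phi\colon X\to\mathbb A^m$ be a morphism. For a group $\Gamma$ of characters of $T$, let $\tau(\Gamma)$ be the transcendence degree of the coordinates of $\phi$ over the subfield $k(S)(\gamma\circ\pi\mid\gamma\in\Gamma)$ of $k(X)$.

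**Proposition 2.16.** *There are a dense open subset $X'\subseteq X$ and a finite set $\mathcal F$ of groups of characters with the following property. Suppose that $\xi\in X'(\mathbb C)$ satisfies*

- *$\sigma(\xi)\in S(k)$,*
- *$\pi(\xi)$ is a generic point over $k$ of a subtorus $T_0$, and*
- *$\operatorname{trdeg}_kk(\xi)=\nu+\dim T_0$.*

*Then*
$$\operatorname{trdeg}_kk(\phi(\xi))\le\tau(\Gamma)+\operatorname{rank}(\Gamma|_{T_0})$$
*for every $\Gamma$, with equality for some $\Gamma\in\mathcal F$.*

*Proof.* Let $V\subseteq S\times\mathbb A^m\times T$ be the closure of the image of $(\sigma,\phi,\pi)$. Apply Lemma 2.15 to its fibres $V_q\subseteq T$, where $q\in(S\times\mathbb A^m)(\mathbb C)$. Let $\mathcal F$ consist of the groups $H^\perp$ of characters that are trivial on $H$, for $H\in\mathcal H$.

By generic smoothness we can choose $X'$ smooth, and smooth over $S\times T$. We can also require that it maps submersively to an open subset of $V$ on which both $V$ and the projection of $V$ to the closure of its image in $S\times\mathbb A^m$ are smooth.

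Identify the tangent spaces of $T$ with $\mathfrak t=\operatorname{Lie}T$. For a subspace $\mathfrak b\subseteq\mathfrak t$, put
$$E_{\mathfrak b}=\ker d\sigma\cap d\pi^{-1}(\mathfrak b).$$
This is a subbundle of rank $\nu+\dim\mathfrak b$ of the tangent bundle of $X'$. Let $\mathfrak t_\Gamma\subseteq\mathfrak t$ be the annihilator of $\Gamma$. By the Jacobian criterion, the generic rank of $d\phi$ on $E_{\mathfrak t_\Gamma}$ is $\tau(\Gamma)$. Shrink $X'$ so that this rank is constant for each $\Gamma\in\mathcal F$.

Now fix $\xi$. Put $s=\sigma(\xi)$, $t=\pi(\xi)$, $q=(s,\phi(\xi))$ and $\mathfrak t_0=\operatorname{Lie}T_0$. Let $e(\mathfrak b)$ be the rank of $d\phi$ on $E_{\mathfrak b}$ at $\xi$. Let $Z$ be the component through $\xi$ of the preimage of $\{s\}\times T_0$ in $X'$. It is smooth, defined over $k$ and of dimension $\nu+\dim T_0$. So $\xi$ is a generic point of $Z$ over $k$, and
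$$\operatorname{trdeg}_kk(\phi(\xi))=e(\mathfrak t_0).$$
The subspace $\mathfrak t_0\cap\mathfrak t_\Gamma$ has codimension $\operatorname{rank}(\Gamma|_{T_0})$ in $\mathfrak t_0$. Moreover, $e(\mathfrak t_0\cap\mathfrak t_\Gamma)\le e(\mathfrak t_\Gamma)\le\tau(\Gamma)$. This proves the inequality.

For the equality, put $\mathfrak a=d\pi(\ker d\sigma\cap\ker d\phi)$ at $\xi$. By the choice of $X'$, this is the tangent space of $V_q$ at $t$. With $\kappa=\dim\ker d(\sigma,\phi,\pi)_\xi$, linear algebra gives
$$e(\mathfrak b)=\nu-\kappa+\dim\mathfrak b-\dim(\mathfrak a\cap\mathfrak b).\tag{3}$$
Since $\xi$ is generic in $Z$, the maps $\phi$ and $(\phi,\pi)$ have constant rank on $Z$ near $\xi$. So $\pi$ has constant rank $\dim(\mathfrak a\cap\mathfrak t_0)$ near $\xi$ on the fibre of $\phi|_Z$ through $\xi$. Hence there is an irreducible $C\subseteq V_q\cap T_0$ of this dimension containing $t$.

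Let $H$ and $D$ be as in Lemma 2.15, and put $\mathfrak h=\operatorname{Lie}H$. The tangent space of $D$ at $t$ lies in $\mathfrak a\cap\mathfrak h$, so
$$\dim(\mathfrak a\cap\mathfrak t_0)\le\dim(\mathfrak a\cap\mathfrak h)+\dim(\mathfrak t_0\cap\mathfrak h)-\dim\mathfrak h.$$
By (3) this says that
$$e(\mathfrak t_0)\ge e(\mathfrak h)+\dim\mathfrak t_0-\dim(\mathfrak t_0\cap\mathfrak h)=\tau(H^\perp)+\operatorname{rank}(H^\perp|_{T_0}).\qquad∎$$

### 2.6 Proof of the main result

We now combine the results of the previous two sections with the Siegel–Shidlovskii theorem.

**Theorem 2.17.** *Let $f=(f_1,\ldots,f_m)$ be E-functions of $d$ variables and let $Y\subseteq\mathbb A^d_k$ be an irreducible closed subvariety. There exist a smooth irreducible affine variety $S$, an étale morphism $u\colon S\to Y$, a finitely generated subgroup $\Lambda\subseteq k[S]$ and a finite set $\mathcal F$ of subgroups of $\Lambda$ such that, for every $s\in S(k)$, formula (1) holds and the minimum is attained in $\mathcal F$.*

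*Proof.* We may assume that all $f_i$ are nonzero. Start with $B=k[Y]$ and let $\eta\in B^d$ be the tuple of coordinate functions. We claim that $F_i=f_i(z\eta)\in B[[z]]$ is a family of E-functions.

To find a differential equation, we may assume that $\eta\neq0$, and after a linear change of variables over $K$ that $\eta=(1,0,\ldots,0)$. There is a nontrivial equation $\sum_jp_j(x)\,\partial_{x_1}^jf_i=0$ with $p_j\in K[x]$. Divide it by the largest power of $x_d$ dividing all $p_j$ and put $x_d=0$. Repeating this for $x_{d-1},\ldots,x_2$ gives a nontrivial equation for $F_i$. The same argument applies to $f_i(z\alpha)$ for $\alpha\in k^d$. The coefficient of $z^j/j!$ in that series is $\sum_{|\mu|=j}a_\mu\alpha^\mu$, which satisfies the required bounds. This proves the claim.

Apply Proposition 2.11 and Lemma 2.4 to each $F_i$, and apply Theorem 2.13 to the direct sum of the resulting systems. After enlarging $B$ we obtain $\nu$ and
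$$y=(y_0,e^{\lambda_1z},\ldots,e^{\lambda_rz}).$$
The entries of $y_0$ lie in $\sum_iB[z][\partial]F_i$, and each $F_i$ is a $B[z^{\pm1}]$-linear combination of them. We may assume that $S=\operatorname{Spec}B$ is smooth and that $u\colon S\to Y$ is étale. Put $\Lambda=\langle\lambda_1,\ldots,\lambda_r\rangle$ and identify $\Lambda$ with the character group of $T=\mathbb G_m^r$.

The entries of $y$ are holomorphic functions on $S(\mathbb C)\times\mathbb C$. For $s\in S(\mathbb C)$ put
$$t(s)=(e^{\lambda_1(s)},\ldots,e^{\lambda_r(s)}),\qquad\xi(s)=\big(s,\,y_0(s,1),\,t(s)\big).$$
Let $X$ be the Zariski closure over $k$ of the image of $\xi$. Its coordinate ring is a ring of holomorphic functions on the connected manifold $S(\mathbb C)$, so $X$ is irreducible. Let $\sigma$ and $\pi$ be its projections to $S$ and $T$. Setting $z=1$ in the linear combinations above gives a morphism $\phi\colon X\to\mathbb A^m$ with $\phi\circ\xi=f\circ u$. The two definitions of $\tau(\Gamma)$ therefore agree.

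Let $s\in S(k)$. The entries of $y(s,z)$ are E-functions, and they solve a system without a pole at $z=1$. So the Siegel–Shidlovskii theorem and Theorem 2.13 give
$$\operatorname{trdeg}_kk(\xi(s))=\nu+\operatorname{rank}\Lambda(s).\tag{4}$$
The characters $\lambda\in\Lambda$ with $\lambda(s)=0$ form a saturated subgroup, which defines a subtorus $T_s$ of dimension $\operatorname{rank}\Lambda(s)$. By the Lindemann–Weierstrass theorem, $t(s)$ is a generic point of $T_s$ over $k$. In particular, $k(\xi(s))$ has transcendence degree $\nu$ over $k(t(s))$.

Next, let $g=\sum_\lambda g_\lambda\cdot[\lambda]$ be a nonzero element of $k[S\times T]$, written as a sum of distinct characters with nonzero coefficients $g_\lambda\in B$. On a dense open subset of $S$, the $g_\lambda(s)$ are nonzero and the corresponding $\lambda(s)$ are distinct. At its algebraic points, $g(s,t(s))=\sum g_\lambda(s)e^{\lambda(s)}$ is nonzero by the Lindemann–Weierstrass theorem. This proves the following.

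$(**)$ *Every dense open subset of $S\times T$ contains $(s,t(s))$ for all algebraic points $s$ of some dense open subset of $S$.*

So $X\to S\times T$ is dominant, and by (4) its general fibre has dimension at least $\nu$.

Conversely, by Theorem 2.13, any $\nu+r+1$ entries of $y$ satisfy a nonzero polynomial relation over $B[z]$. Divide this relation by the largest possible power of $z-1$ and set $z=1$. The result is a nonzero relation over $B$ among the corresponding coordinates on $X$. Thus $\dim X\le\dim S+\nu+r$, and the general fibre has dimension exactly $\nu$.

Let $X'$ and $\mathcal F$ be given by Proposition 2.16. Over a dense open subset of $S\times T$, the fibres of $X\smallsetminus X'$ are empty or have dimension less than $\nu$. Such a fibre cannot contain $\xi(s)$ for $s\in S(k)$, because $k(\xi(s))$ has transcendence degree $\nu$ over $k(t(s))$. By $(**)$ we can therefore shrink $S$ so that $\xi(s)\in X'(\mathbb C)$ for all $s\in S(k)$.

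By (4), Proposition 2.16 now applies to $\xi(s)$ with $T_0=T_s$. Since $\operatorname{rank}(\Gamma|_{T_s})=\operatorname{rank}\Gamma(s)$, the theorem follows. ∎

### 2.7 Systems, lifting of relations and algebraic values

We finish with the three consequences announced in the introduction. In the first two, $Y=\mathbb A^d$ and $S,u,\Lambda$ are as in the proof of Theorem 2.17. We write $\tau=\tau(0)$ for the transcendence degree of $k(x)(f)$ over $k(x)$.

**Corollary 2.18.** *Assume that $k(x)(f)$ is stable under all $\partial/\partial x_i$. Let $\Lambda_f$ be the group of all $\lambda\in\Lambda$ such that $e^\lambda$ is algebraic over $k(x)(f)$. Then the nonzero elements of $\Lambda_f$ are nonconstant, and for every $s\in S(k)$,*
$$\operatorname{trdeg}_kk\big(f(u(s))\big)=\tau-\operatorname{rank}\{\lambda\in\Lambda_f\mid\lambda(s)=0\}.$$

*Proof.* We first show that every $\lambda\in\Lambda$ is homogeneous of degree one. A minimal operator $P_i$ of $F_i=f_i(zx)$ can be chosen with coprime coefficients in $k[x,z]$, and it is then unique up to a scalar. The substitutions $(x,z)\mapsto(bx,z/b)$ with $b\in k^\times$ fix $F_i$. So $P_i$ is homogeneous when the $x_j$ and $\partial$ have weight $1$ and $z$ has weight $-1$.

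Hence $\chi_{P_i}$ is a homogeneous polynomial in $x$ and $\partial$, and its roots satisfy Euler's identity $\sum_jx_j\,\partial\lambda/\partial x_j=\lambda$. Only these roots occur as frequencies in a fundamental matrix at $\infty$ of the system for $y_0$. The frequencies used in Lemma 2.7(2) are therefore integer combinations of them. So Euler's identity holds on $\Lambda$. In particular, $0$ is the only constant in $\Lambda$.

Next we show that the differential field $k(S)(f,e^\Lambda)$ has constants $k$. Let $g_1/g_2$ be constant, with $g_1,g_2\in k[S][f,e^\Lambda]$, and choose $s\in S(k)$ with $g_2(s)\ne0$. Near $z=1$, lift the line $z\mapsto z\,u(s)$ to a curve in $S$ through $s$. Along this curve the elements of $k[S]$ are algebraic over $k(z)$, the $f_i$ are E-functions, and $e^\lambda$ becomes $e^{\lambda(s)z}$. Analytic continuation towards $z=0$ turns $g_1$ and $g_2$ into Puiseux series with coefficients in $k$, the second one nonzero. So $g_1/g_2\in k$.

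The Kolchin–Ostrowski theorem [Kol68] now applies. It says that if exponentials $e^\lambda$ are algebraically dependent over $k(S)(f)$, then a nontrivial monomial in them lies in $k(S)(f)$. So $e^\Gamma$ has transcendence degree $\operatorname{rank}\Gamma-\operatorname{rank}(\Gamma\cap\Lambda_f)$ over $k(S)(f)$. By $(**)$, its transcendence degree over $k(S)$ is $\operatorname{rank}\Gamma$. Therefore
$$\tau(\Gamma)=\tau-\operatorname{rank}(\Gamma\cap\Lambda_f).$$
It follows that
$$\tau(\Gamma)+\operatorname{rank}\Gamma(s)\ge\tau-\operatorname{rank}\{\lambda\in\Gamma\cap\Lambda_f\mid\lambda(s)=0\}.$$
For $\Gamma=\Lambda_f$ equality holds and the right-hand side is minimal. The claim follows from (1). ∎

The last assertion of Corollary 1.2 follows because $u(S)$ contains the complement of a hypersurface.

For arbitrary $f$ we have $\tau(\Gamma)+\operatorname{rank}\Gamma\ge\tau$. So, by (1), the values have transcendence degree $\tau$ whenever no nonzero element of $\Lambda$ vanishes at $s$.

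**Corollary 2.19.** *There is a hypersurface in $\mathbb A^d$ outside of which the following holds. Let $\alpha\in k^d$ satisfy $\operatorname{trdeg}_kk(f(\alpha))=\tau$; for example, $\alpha=u(s)$ where no nonzero element of $\Lambda$ vanishes at $s$. Then every polynomial relation over $k$ among $f_1(\alpha),\ldots,f_m(\alpha)$ is the specialization of a polynomial relation over $k[x]$ among $f_1,\ldots,f_m$.*

*Proof.* An element of $k(x)(f)$ that is algebraic over $k(x)$ is meromorphic on $\mathbb C^d$, so it is a rational function. It lies in $k(x)$, since $k(x)$ is algebraically closed in $\mathbb C(x)$. Thus the generic fibre of $\operatorname{Spec}k[x,f]\to\mathbb A^d$ is geometrically integral of dimension $\tau$. The same holds for all fibres outside a hypersurface.

For $\alpha$ outside this hypersurface, the specialized relations form a prime ideal of dimension $\tau$. It is contained in the ideal of all relations among the values, which is also prime of dimension $\tau$. So the two ideals are equal. ∎

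**Corollary 2.20.** *For an E-function $f$ of $d$ variables, the set $\{\alpha\in k^d\mid f(\alpha)\in k\}$ is Zariski closed in $k^d$.*

*Proof.* Let $Y$ be an irreducible component of the closure of this set, and apply Theorem 2.17 to $Y$. For a dense set of $s\in S(k)$ there is a $\Gamma\in\mathcal F$ with $\tau(\Gamma)=0$ and $\Gamma(s)=0$. As $\mathcal F$ is finite, a single $\Gamma$ works on a dense set, and then $\Gamma=0$. So $\tau(0)=0$, and $f$ satisfies a nontrivial equation $\sum_ip_if^i=0$ on $Y(\mathbb C)$ with $p_i\in k[Y]$.

Let $\alpha\in Y(k)$. We may assume that $\dim Y>0$. Choose an irreducible curve in $Y$ through $\alpha$ on which not all $p_i$ vanish, and a point above $\alpha$ on its normalization. Divide the equation by a power of a uniformizer at this point, so that the coefficients are regular there and not all zero. Evaluating shows that $f(\alpha)\in k$. ∎
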